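# Logarithmic Kodaira dimension of algebraic fiber spaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the logarithmic and orbifold Iitaka inequalities in characteristic $p>0$, over an arbitrary base, when the geometric generic fiber is an abundant log canonical pair admitting a log resolution.

## 1. Introduction

Let $f:X\to Y$ be a morphism of normal projective varieties over an algebraically closed field $k$, with $f_*\mathcal O_X=\mathcal O_Y$, and let $\Delta=\sum d_ZZ$ be an effective $\mathbb Q$-divisor on $X$. Cao and Păun [CP] established the inequality
$$\kappa(K_X+\Delta)\ge \kappa(K_F+\Delta_F)+\kappa(Y),$$
where $F$ is a general fiber, when $k=\mathbb C$, the pair is klt and $Y$ is an abelian variety. Over $\mathbb C$ the logarithmic and orbifold forms of Iitaka's conjecture are now proved in [O1]. Here we treat these forms **in characteristic $p>0$**, which is assumed from now on. The base is arbitrary and coefficients equal to one are allowed.

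A pair $(F,\Delta_F)$ is *log smooth* if $F$ is smooth and projective and $\Delta_F$ is snc with rational coefficients in $[0,1]$. Its log canonical ring is denoted by $R(F,\Delta_F)$. The pair is *abundant* if $\kappa=\kappa(K_F+\Delta_F)\ge0$ and
$$h^0(jK_F+\lfloor j\Delta_F\rfloor+L)=O(j^\kappa)\quad\text{for every divisor }L .$$
Among the strata of $\lfloor\Delta_F\rfloor$, including $F$ itself, consider those for which the residue map is injective on $R(F,\Delta_F)$. A minimal one, $S$, is called a *source*, after [Ko2]. We write $\operatorname{Var}(S)$ for the least transcendence degree over $k$ of a field over which $S$ is birationally defined.

If a prime divisor $Z\subset X$ does not dominate $Y$, then $\operatorname{ord}_Z|_{k(Y)}=e_Zv_Z$ for a normalized divisorial valuation $v_Z$. Let $\kappa(f,\Delta)$ be the Iitaka dimension of the ring of rational $j$-canonical forms $\theta$ on $Y$, $j\geq 0$, such that
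$$e_Z\,(v_Z(\theta)+j)\ge j(1-d_Z)\quad\text{for all these }Z. \tag{1.1}$$
This is the Kodaira dimension of Campana's orbifold base [Ca], written birationally.

**Theorem 1.1.** *Assume that the geometric generic fiber of $(X,\Delta)\to Y$ is log canonical and has a log resolution $F$. Let $\Delta_F$ be the positive part of the crepant boundary. If $(F,\Delta_F)$ is abundant, with source $S$, and $\kappa(f,\Delta)\ge0$, then*
$$\kappa(K_X+\Delta)\ \ge\ \kappa(K_F+\Delta_F)+\max\{\kappa(f,\Delta),\operatorname{Var}(S)\}.$$

For smooth $Y$ we have $\kappa(f,\Delta)\ge\kappa(Y)$. For a smooth open variety $U$, let $\bar\kappa(U)$ be defined by the pluricanonical forms on $U$ having at most logarithmic poles along every divisorial valuation.

**Theorem 1.2.** *Let $U\to V$ be a dominant morphism of smooth varieties. Assume that its geometric generic fiber is $F\setminus\Delta_F$, where $(F,\Delta_F)$ is log smooth and abundant and $\Delta_F$ is reduced. Then $\bar\kappa(U)\ge\bar\kappa(F\setminus\Delta_F)+\bar\kappa(V)$.*

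The abundance hypothesis is expected to hold whenever $\kappa(K_F+\Delta_F)\geq0$. We have not been able to remove it in general. It does hold in the following cases.

**Corollary 1.3.** *Suppose $\kappa(K_F+\Delta_F)\ge0$. Both theorems hold without the abundance hypothesis if $\kappa(K_F+\Delta_F)\ge\dim F-2$, or if $(F,\Delta_F)$ has a good minimal model, or if $\dim F=3$ and $p>42$.*

Over $\mathbb C$, fibers with a good minimal model were treated by Kawamata [Ka], fibers of log general type by Kovács–Patakfalvi [KP], and abundant log canonical fibers by Hashizume [Ha]. See also [HPS], [O2] and [FX]. In characteristic $p$, the results we know of concern small dimensions [CZ], [EZ], or combine a special base with a hypothesis on the action of Frobenius on the fiber [Pa], [Ej], [Ba]. The geometric generic fiber cannot be replaced by the generic fiber [CEKZ]; see also Remark 5.2.

Here is the plan of the proof. Each valuation of the base field gives a norm on $R(F,\Delta_F)$, a variant of Temkin's Kähler seminorm [Te], which stands in for the $L^{2/m}$ norm. We look for forms of norm at most one for all valuations at once.

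The key to the log canonical case is an extension theorem from a source, with no loss in these norms (Theorem 3.6). In characteristic zero the comparison with a source rests on mixed Hodge theory. Here it comes from the Cartier operator and the compactness of Berkovich spaces. The iteration is modelled on those of Siu, Păun [Pă] and Hacon–McKernan [HM].

On the source the pair is klt, and there are two extreme cases, as in [CP]. If a certain threshold is infinite, we construct the forms directly. If it is finite, we construct a height function, in the spirit of [BDHS], and show that the pair is defined over the smaller field of elements of height zero. We borrow Viehweg's product and bootstrap tricks [Vi]. The descent plays the role of Kollár's ampleness lemma [Ko1].

Section 2 collects the tools, and Section 3 contains the propagation and extension results. The theorems are proved in Section 4. Section 5 gives the corollary and two examples.

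## 2. Valuations and the Cartier operator: a few tools

Let $\Omega\supset k$ be algebraically closed of finite transcendence degree. Let $(F,\Delta)$ be a log smooth pair of dimension $n$ over $\Omega$, with $\kappa=\kappa(K_F+\Delta)\ge0$, and put $\mathcal K=\Omega(F)$.

We write $K=K_F$, $q=p^e$, $dx=dx_1\wedge\dots\wedge dx_n$ and $d\log x=dx/x_1\cdots x_n$. Elements of $H^0(jK+N)$ are regarded as rational $j$-canonical forms. For finite tuples, $\Phi\Psi$ and $\Phi^i$ denote the tuples of all products, and $\langle\Phi\rangle$ is the $\Omega$-span. Degrees refer to an effective very ample divisor $H$, and $L$ is a sufficiently large multiple of $H$.

### 2.1. Norms

All valuations are real and trivial on $k$. Let $(\Omega',v)$ be any algebraically closed valued extension of $\Omega$. A *Gauss valuation* is an extension $w$ of $v$ to $\Omega'(F)$ whose residue field extension has transcendence degree $n$.

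Such a $w$ has the same value group as $v$. If $x$ lifts a $p$-basis of its residue field, the monomials $x^a$, $0\le a_i<p$, form a basis of $\mathcal O_w$ over $\mathcal O_w^p$. We call such an $x$ *adapted*, and set $w(g\,dx^{\otimes j})=w(g)$. The same rule gives the order of a form along a divisorial valuation. By Abhyankar's inequality, valuations of either kind restrict on subfields containing the constants to valuations of the same kind, or to trivial ones.

A pluricanonical form $\sigma$ is *integral* if $w(\sigma)\ge0$ for all Gauss valuations $w$. The integral elements form a graded $k$-subalgebra $R^\circ(F,\Delta)\subset R(F,\Delta)$. Integrality is preserved when $\Omega$ is enlarged.

The Cartier operator $C$ satisfies $C(g^p\eta)=gC(\eta)$ and $C(d\log x)=d\log x$. We extend it by $C^e(\eta\otimes\xi^{q})=C^e(\eta)\otimes\xi$. It commutes with residues, and it maps $H^0(K+B+qN)$ into $H^0(K+B+N)$ for reduced $B$. Expansion in an adapted basis gives, for Gauss valuations,
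$$w(C^e\eta)\ge w(\eta)/q,\qquad w(d\log x)\ge0. \tag{2.1}$$
For a normalized divisorial valuation we have $w(C^e\eta)\ge\lfloor w(\eta)/q\rfloor$.

For a tuple $\Phi$ put $[\Phi](w)=-\min_{\phi\in\Phi} w(\phi)$. For a field $\mathcal M$, let $\mathbb D(\mathcal M)$ be the $\mathbb Q$-vector space of functions on valuations spanned by the $[\Phi]$ with $\Phi\subset\mathcal M^\times$. It is closed under $\max$ and $\min$. The letter $\mathbf M$ denotes an unspecified element of $\mathbb D(\Omega)$.

Let $\mathbf A\ge0$ be a positive multiple of $[1,a_1,a_2,\dots]$, where $(a_i)$ is a transcendence basis of $\Omega/k$. Let $\mathbf L=[\Phi_0]\geq 0$, where $\Phi_0\ni1$ is a basis of $H^0(L)$. Any tuple becomes integral over $k[a,\Phi_0]$ after multiplication by a nonzero element of this ring. Hence each $\mathbf N\in\mathbb D(\mathcal K)$ satisfies
$$\mathbf N\le c(\mathbf L+\mathbf A)-[u]\quad\text{for some }c\text{ and }0\ne u\in H^0(cL). \tag{2.2}$$
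Likewise, a term $\mathbf M$ in an upper bound for $[\sigma]$ can be replaced by $c\mathbf A$ after multiplying $\sigma$ by an element of $\Omega^\times$.

### 2.2. Three lemmas

**Lemma 2.1.** *Let $B$ be a reduced snc divisor, and let $N=N_0+lH$ with $N_0$ fixed and $l\gg0$.*

(a) *$H^0(K+B+N)$ is spanned by forms $\phi\,d\log x$ with $\phi\in H^0(N)$.*

(b) *If $E\ge0$ and $\deg E<q$, then $C^e:H^0(K+qN-E)\to H^0(K+N)$ is onto.*

(c) *If $B$ is smooth and shares no component with $E\geq0$, then $C^e:H^0(K+B+qN-E)\to H^0(K+B+N)$ is onto for $e\gg0$.*

*Proof.* (a) Locally $\omega_F(B)$ is generated by forms $g\,d\log x$ with $g$ regular. Clear denominators and use Serre vanishing.

(b) In the same way, $H^0(K+N)$ is spanned by multiples of Jacobians
$$J(y)=y_0^{n+1}\,d(y_1/y_0)\wedge\dots\wedge d(y_n/y_0)$$
of finite separable projections $y:F\to\mathbb P^n$ given by sections of $H$. Some nonzero homogeneous polynomial $g(y)$ of degree $\deg E$ vanishes on $E$. Scale $g$ so that it contains a monomial $y^b$ with coefficient $1$. Then $C^e\big(g\prod y_i^{q-1-b_i}J(y)\big)=J(y)$, because the other monomials are killed.

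(c) Apply (b) to $F$ and to $B$, and use the residue sequence and Serre vanishing. ∎

**Lemma 2.2.** *Let $\Phi\subset H^0(iK+N)$ be base point free. Every $\sigma\in H^0(j(K+\lceil\Delta\rceil)+iK+N)$ satisfies $[\sigma]\le[\Phi]+\mathbf M$ on Gauss valuations.*

*Proof.* If $j=0$, then $\sigma$ is integral over $\Omega[\Phi]$. In general, choose $\Psi$ spanning $H^0(K+\lceil\Delta\rceil+L)$ as in Lemma 2.1(a), so that $[\Psi]\le\mathbf L+\mathbf M$. Apply the first case to $\sigma\Phi_0^j$ and $\Phi\Psi^j$. ∎

Let $\mathcal L\subset\mathcal K$ be the field of ratios of elements of $R(F,\Delta)$ of equal degree. It is algebraically closed in $\mathcal K$. Take $m$ sufficiently divisible and $0\neq s\in H^0(m(K+\Delta))$, with zero divisor $D$. We may assume that $\Sigma=H^0(D)$ generates $\mathcal L$ and that $\Sigma\subset H^0(L)$.

The *test valuations* are the Gauss valuations and the prime divisors of $F$. We put $\mathbf D(w)=w(s)$ on the former and $\mathbf D(w)=\operatorname{mult}_wD$ on the latter, and
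$$\Gamma(\mathbf N+a\mathbf D)=\{\phi\in\mathcal K:\ [\phi]\le\mathbf N+a\mathbf D\text{ on all test valuations}\}.$$

Let $V$ be the $\mathcal L$-span of $\bigcup_aH^0(L+aD)$. If the pair is abundant, then $\dim_{\mathcal L}V<\infty$. Indeed, $\rho$ independent elements give $\rho\dim\langle\Sigma^i\rangle\le h^0(L+(a+i)D)$ for some $a$ and all $i$.

For $1\le i\le m$, let $B_i$ be the sum of the components of $\Delta$ with coefficient $>1-i/m$. Extend this sequence periodically and put $P_j=\sum_{i\le j}(K+B_i)$. Thus $B_1=\lfloor\Delta\rfloor$, $B_m=\lceil\Delta\rceil$ and $P_m=m(K+\Delta)$.

**Lemma 2.3.** *Let $\mathcal M\supset\Omega$ be a subfield over which $\mathcal L$ is purely inseparable. Assume $\dim_{\mathcal L}V<\infty$, and let $\pi:V\to\mathcal M$ be $\mathcal M$-linear. There are $\mathbf N\in\mathbb D(\mathcal K)$, $c\ge0$ and a divisor $E$ such that*
$$[\pi\phi]\le[\phi]+\mathbf N+c\mathbf D\ \text{ on Gauss valuations},\qquad \pi H^0(L+aD)\subset H^0(E+aD)$$
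*for all $\phi$ and $a$.*

*Proof.* Since $\mathcal M$ is separably closed in $\mathcal K$, we have $\bigcap_q\mathcal M\mathcal K^q=\mathcal M$. So an $\mathcal M$-basis of $V$ is independent over $\mathcal M\mathcal K^q$ for large $q$, and $\pi$ extends to a $\mathcal K^q$-linear endomorphism of $\mathcal K$. For a fixed $n$-form $\eta\neq0$, such an endomorphism can be written
$$\phi\mapsto\sum_i b_i\,\big(C^e(b_i'\phi\eta)/\eta\big)^q .$$
Apply (2.1) and its divisorial version, and note that $\eta^m/s\in\mathcal K$. ∎

## 3. Some technical results

### 3.1. Propagation of bounds on a klt pair

In this subsection $\lfloor\Delta\rfloor=0$. By Lemma 2.2, after scaling $s$ and $\mathbf A$ we have $\mathbf D\ge-\mathbf A$.

**Lemma 3.1.** *Every $\mathbf N\in\mathbb D(\mathcal K)$ satisfies $\mathbf N\le c\mathbf D+\mathbf M$ on Gauss valuations, for some $c\ge0$.*

*Proof.* Let $\Psi$ be a basis of $H^0(K+L)$. As $m\Delta\le(m-1)\lceil\Delta\rceil$, Lemma 2.2 gives $[s\Phi_0]\le[\Psi]+\mathbf M$, that is, $\mathbf L-[\Psi]\le\mathbf D+\mathbf M$.

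Let $0\neq u\in H^0(cL)$. By Lemma 2.1(b), for a fixed large $q$ each member of $\Psi$ equals $C^e(u\eta)$ with $\eta\in H^0(K+(q-c)L)$. Then (2.1) and Lemma 2.2 give $c\mathbf L-[u]\le q(\mathbf L-[\Psi])+\mathbf M$. Conclude by (2.2). ∎

**Proposition 3.2.** *Let $l\geq1$. Let $\mathbf N\in\mathbb D(\mathcal K)$ take integer values on the prime divisors of $F$, so that it defines a divisor $N$, and assume $N\ge lL$ outside $D$. Let $0\ne u\in\Gamma(j(\mathbf N+b\mathbf D))$ with $b\ge0$, and let $\mu\ge1$ be an integer with $\deg(jlL+\operatorname{div}u)^+\le j\mu$. Put $a_0=\lceil b\rceil+2\mu$. Then for all $\varepsilon>0$ and $i\ge0$,*
$$\Sigma^iH^0(lL)\subset\big\langle\Gamma(\mathbf N+\varepsilon\mathbf A+(a_0+i)\mathbf D)\big\rangle .$$
*If $i\ge1$, the elements of this set $\Gamma$ lying in $H^0(N+(a_0+i)D-\lceil\Delta\rceil)$ span a space containing $H^0(lL+D-\lceil\Delta\rceil)$.*

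*Proof.* Write $L$ for $lL$. For $t\geq0$ and an integer $a$, let $\Gamma_i(t,a)$ be the set of $\sigma\in H^0(P_i+N+aD)$ such that $[\sigma]\le\mathbf N+t\mathbf A+a\mathbf D$ on Gauss valuations. Division by $s$ identifies $\Gamma_m(t,a)$ with $\Gamma_0(t,a+1)$.

*(A) If $\theta\in\mathcal K$, $i<m$ and $\theta H^0(P_i+L)\subset\langle\Gamma_i(t,a)\rangle$, then $\theta H^0(P_{i+1}+L)\subset\langle\Gamma_{i+1}(t',a)\rangle$ for all $t'>t$.*

By Lemma 2.1(a) it is enough to treat $\xi=\phi\,d\log x$ with $\phi\in\theta H^0(P_i+L)$. After scaling, $\xi\in\Gamma_{i+1}(t+t_1,a)$ for some $t_1$. Now $\xi=C^e(\phi^{q-1}\xi)$ is a linear combination of forms $C^e(\sigma_1\cdots\sigma_{q-1}\xi)$ with $\sigma_\nu\in\Gamma_i(t,a)$. These belong to $\Gamma_{i+1}(t+t_1/q,a)$.

*(B) Let $a>b$ and $0<\delta<1/\mu$, and suppose that $a'=a-\delta(a-b)$ is an integer. If $H^0(L)\subset\langle\Gamma_0(t,a)\rangle$, then $H^0(K+L)\subset\langle\Gamma_1(t',a')\rangle$ for all $t'>(1-\delta)t$.*

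Put $r=\lceil\delta q/j\rceil$. Consider the forms $C^e(\xi u^r\sigma_1\cdots\sigma_{q-1-jr})$, where $\sigma_\nu\in\Gamma_0(t,a)$ and $\xi$ runs through a fixed spanning set of $H^0(K+L)$, scaled as in (A). For large $q$ their span contains $H^0(K+L)$, by Lemma 2.1(b) with $E=r(jL+\operatorname{div}u)^+$. They lie in $\Gamma_1((1-\delta)t+O(1/q),a')$, by (2.1) and $\mathbf D\ge-\mathbf A$.

By Lemma 3.1, $H^0(L)\subset\langle\Gamma_0(t,a)\rangle$ for some $t$ and some $a\ge a_0$. Applying (B) once and (A) $m-1$ times replaces $(t,a)$ by $((1-\delta)t+\varepsilon',a'+1)$, for any $\varepsilon'>0$. While $a>a_0$, take $\delta=2/(a-b)$, which lowers $a$ by one. Then take $\delta=1/(a_0-b)$ repeatedly, which keeps $a=a_0$ and makes $t$ arbitrarily small.

This proves the case $i=0$, and further cycles of (A) give all $i$. For the last assertion, replace $B_m$ by $0$ in the final use of (A). ∎

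**Corollary 3.3.** *Assume the pair is abundant, and let $\mathcal M$ be as in Lemma 2.3. There are an $\mathcal M$-linear map $\pi:V\to\mathcal M$, with $\psi=\pi(1)\in\Omega[\Sigma]\setminus\{0\}$, and integers $c,c'$ such that for all $t,a$*
$$\pi\,\Gamma(\mathbf L-t\mathbf A+a\mathbf D)\subset\Gamma((c-t)\mathbf A+(a+c')\mathbf D). \tag{3.1}$$
*With other constants $c,c'$, there are tuples $\Pi_i$, $i\geq0$, satisfying*
$$\Pi_i\subset\mathcal M\cap\Gamma(c\mathbf A+(i+c')\mathbf D),\qquad \psi\,(\langle\Sigma^i\rangle\cap\mathcal M)\subset\langle\Pi_i\rangle. \tag{3.2}$$

*Proof.* Start with $\pi(1)=1$. A prime divisor outside $D$ along which some element of $\mathcal L$ has a pole lies in the zero set of a nonzero element of $\Omega[\Sigma]\cap\mathcal M$. So after multiplying $\pi$ by such an element, we may take the divisor $E$ of Lemma 2.3 to be a multiple of $D$. Lemma 3.1 and a scaling of $\pi$ give (3.1). For (3.2), apply $\pi$ to Proposition 3.2 with $\mathbf N=\mathbf L$ and $u=1$. ∎

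### 3.2. Extension from a source

Now let $(F,\Delta)$ be log smooth and abundant, with source $S$. By minimality, some nonzero homogeneous $s_0\in R(F,\Delta)$ has zero residue on every smaller stratum in $S$. Let $s$ be a general element of $s_0R(F,\Delta)$ of sufficiently divisible degree $m$. Define $\Theta$ by letting $m\Theta$ be the polar divisor of $\operatorname{Res}_Ss$. Then $(S,\Theta)$ is log smooth and klt, and $\kappa(K_S+\Theta)\ge\kappa$.

By blowing up strata contained in $S$, we make the components of $\Theta$ disjoint [KM, Prop. 2.36]. At each step we replace $\Delta$ by the positive part of its crepant pull-back. This changes neither the ring nor abundance.

Define divisors $T_i$ and $Q_j$ on $S$ from $\Theta$, as $B_i$ and $P_j$ were defined from $\Delta$. Then $K_S+T_i\le(K+B_i)|_S$ by adjunction. A *lift* of a form on $S$ is a form on $F$ having it as residue. We take $H$ general.

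**Lemma 3.4.** *Let $t\in H^0(S,Q_{rm}+N)$, where $N$ is a nonnegative multiple of $H$. If $L$ is large, depending on $r$ and $N$, then for $i\ge0$ and $0\le j\le rm$ the space $t^iH^0(S,Q_j+L)$ lifts to $H^0(F,P_{irm+j}+iN+L)$. Moreover, $(S,\Theta)$ is abundant and $\kappa(K_S+\Theta)=\kappa$.*

*Proof.* The case $i=0$ is Serre vanishing. Assume the assertion for $(i,j)$, and consider the forms
$$C^e(s^{ir}\eta\,\sigma_1\cdots\sigma_{q-1}),\qquad\eta\in H^0(F,P_{j+1}+L),$$
where the $\sigma_\nu$ are lifts for $(i,j)$. They lie in the space required for $(i,j+1)$. The span of their residues contains
$$t^i\,C^eH^0\big(S,K_S+T_{j+1}+q(Q_j+L)-E\big),$$
where $E$ is the zero divisor of the function $(\operatorname{Res}s^r/t)^i$. We may assume $t\neq0$. By the definition of $\Theta$, no component of $\Theta$ lies in $E$. So Lemma 2.1(c) gives the case $(i,j+1)$. Multiplication by $H^0(F,N)$ leads from $(i,rm)$ to $(i+1,0)$.

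For the last assertion, fix a large multiple $L_0$ of $H$ and a nonzero form $\xi=\phi\,d\log x\in H^0(S,K_S+L_0)$ such that $\phi$ and $\xi$ lift to $H^0(F,L_0)$ and $H^0(F,P_1+L_0)$. Take $L=lL_0$. The identity
$$t\xi=C^e\big((t^q\phi^l)\,\phi^{q-l-1}\xi\big)$$
shows that $t\xi$ lifts to $H^0(F,P_{rm+1}+N+L_0)$. Hence $h^0(S,Q_{rm}+N)=O(r^\kappa)$. ∎

The next lemma passes from Gauss valuations to arbitrary ones; compare [Te].

**Lemma 3.5.** *Let $t$ be an integral $m$-canonical form on $S$. Let $(\Omega',v)$ be nontrivially valued, and let $w$ be any extension of $v$ to $\mathcal K'=\Omega'(S)$. Then*
$$\sup_x w\big(t/(d\log x)^m\big)\ge0,$$
*where $x$ runs over the $p$-bases of $\mathcal K'$.*

*Proof.* Put $d=\dim S$; the case $d=0$ is clear. Suppose the supremum is $a<0$, and choose $x$ giving a value $>a-m\varepsilon$. Replacing $x_i$ by any function $g$ shows that $w(x_i\partial_ig)\ge w(g)-\varepsilon$.

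The projections of $\mathcal K'$ onto the summands $\mathcal K'^px^b$ are polynomials over $\mathbb F_p$, of degree at most $d(p-1)$, in the operators $x_i\partial_i$. By iteration, the projections onto the summands $\mathcal K'^qx^b$ lower $w$ by at most $d(q-1)\varepsilon$. Hence the Taylor expansion $g\mapsto\sum g_bT^b$ defined by $x_i\mapsto x_i(1+T_i)$ satisfies
$$w(g_b)\ge w(g)-dp\varepsilon|b|.$$

Let $\Omega''$ be a complete algebraically closed extension of $(\mathcal K',w)$. Take $c\in\Omega''$ with $dp\varepsilon<w(c)<2dp\varepsilon$. The substitution $T=cZ$ embeds $\Omega''(S)$ in the fraction field of the Tate algebra $\Omega''\langle Z\rangle$. The Gauss norm induces a Gauss valuation $w'$, with adapted basis $Z$, which equals $w$ on $\mathcal K'$. Since $w'(d\log x)=d\,w(c)$, we get
$$0\le w'(t)\le a+2md^2p\varepsilon .$$
This is false for small $\varepsilon$. ∎

**Theorem 3.6.** *The ring $R^\circ(S,\Theta)$ is integral over the ring of residues of $R^\circ(F,\Delta)$.*

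*Proof.* Let $t\in R^\circ(S,\Theta)$ be homogeneous of positive degree. Passing to powers of $s$ and $t$, we assume that both have degree $m$. Fix $\varepsilon>0$ and a nontrivially valued $(\Omega',v)$, and work over $\Omega'$ with $|\cdot|=\exp(-v)$.

*Step 1: domination of $t$.* We claim that there are a large $l$, a tuple $y$ spanning $H^0(S,lH)$, and tuples $J_i$ spanning $H^0(S,K_S+T_i+lH)$, $1\le i\le m$, with two properties. Each member of $J_i$ has the form $\phi\,d\log x$ with $\phi\in y$, and on the Berkovich space $S^{\rm an}$
$$|t|\max|y|^m<\exp(\varepsilon)\prod_i\max|J_i| . \tag{3.3}$$

Take a point of $S^{\rm an}$ lying over $\zeta\in S$. We first find generators $\omega_i=g_i\,d\log x$ of $K_S+T_i$ at $\zeta$, with $g_i$ regular, such that $|g_i|\le1$ and $|t/\prod\omega_i|<\exp(\varepsilon)$ at our point.

If $\zeta$ is the generic point, Lemma 3.5 does this with $g_i=1$. Otherwise choose étale coordinates $x_1,\dots,x_d$ at $\zeta$, with $|x_i|\le1$ and $x_1(\zeta)=0$, such that $x_1$ defines $\operatorname{Supp}\Theta$ if $\zeta$ lies on it. Put
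$$g_i=x_2\cdots x_d\ \text{ if }\zeta\in T_i,\qquad g_i=c\,x_1\cdots x_d\ \text{ otherwise}.$$
The second case occurs because $T_1=0$. So it suffices to take $|c|$ large.

Multiply the $\omega_i$ by a section $\phi_0$ of a large multiple of $H$ which clears all denominators and does not vanish at $\zeta$. Let $y^\alpha$ consist of $\phi_0$, the $\phi_0g_i$, and a basis scaled to be small. Then (3.3) holds for $y^\alpha$ and $J_i^\alpha=\{\phi_0\omega_i\}$ near our point.

By compactness, finitely many such neighbourhoods cover $S^{\rm an}$. Add one more system $(y^\alpha,J^\alpha_i)$, of very large degree and spanning the complete linear systems, from Lemma 2.1(a). The claim holds for $y=\prod_\alpha y^\alpha$ and $J_i=\bigcup_\alpha J_i^\alpha\prod_{\beta\ne\alpha}y^\beta$.

Put $J=J_1\cdots J_m$, and norm the section ring of $Q_m+mlH$ by the lattices spanned over $\mathcal O_v$ by the powers of $J$. By (3.3) and the spectral radius formula [Be, Thm 1.3.1], there are $r\geq1$ and $c\in\Omega'$ with $v(c)\le2r\varepsilon$ and
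$$c\,t^ry^{rm}\subset\mathcal O_v\text{-span of }J^r. \tag{3.4}$$

*Step 2: lifting with estimates.* Let $L=l'lH$, with $l'\ge rm$ large enough for Lemma 3.4 applied to $t^r$ and $N=0$. The *cost* of a form in $t^{ir}H^0(S,Q_j+L)$ is the infimum of the real numbers $\beta$ for which it has a lift $\sigma\in H^0(F,P_{irm+j}+L)$ with $[\sigma]\le\mathbf L+\beta$ on all Gauss valuations over $(\Omega',v)$. By Lemmas 3.4 and 2.2, lifts exist and each satisfies some such bound.

Let $\phi\in t^{ir}H^0(S,Q_j+L)$ and $\xi=\phi\,d\log x\in t^{ir}H^0(S,Q_{j+1}+L)$, with lifts $\tilde\phi$ and $\tilde\xi$. Then $C^e(\tilde\phi^{\,q-1}\tilde\xi)$ is another lift of $\xi$. Letting $e\to\infty$ in (2.1), we find that the cost of $\xi$ is at most that of $\phi$.

Apply this $rm$ times and then use (3.4). The maximal cost in the tuple $t^{ir}y^{l'}$ grows by at most $2r\varepsilon$ when $i$ increases by one. Fix a nonzero $y_0\in y^{l'}$ and put $g=t/\operatorname{Res}s$. Dividing lifts by $s^{ir}$, we obtain $\phi_i\in H^0(L+irD)$ with
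$$\phi_i|_S=y_0g^{ir},\qquad[\phi_i]\le\mathbf L+ir(\mathbf D+2\varepsilon)+O(1). \tag{3.5}$$

*Step 3: removal of $L$.* Restriction embeds $\mathcal L$ in the function field of $S$, and $g$ is algebraic over $\mathcal L$ by Lemma 3.4. The restriction map on $V$ is $\mathcal L$-linear. So the coordinates of $g^{ir}$ in a basis of $\mathcal L(g)/\mathcal L$ are the values at $\phi_i$ of finitely many fixed linear forms on $V$.

Fix a Gauss valuation $w$ over $(\Omega',v)$. By Lemma 2.3 and (3.5), these coordinates have value at least $-ir(\mathbf D(w)+2\varepsilon)-O(1)$. Let $i\to\infty$ and then $\varepsilon\to0$. Every conjugate of $g$ over $\mathcal L$ then has value at least $-\mathbf D(w)$, for any extension of $w|_{\mathcal L}$. The same argument applies to the prime divisors of $F$, and for trivial $v$ there is nothing to prove.

Thus, if $T^\nu+\sum c_iT^{\nu-i}$ is the minimal polynomial of $g$ over $\mathcal L$, then $c_is^i\in R^\circ(F,\Delta)$. This gives the required equation for $t$. ∎

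## 4. Proof of the main theorem

The results of the introduction will follow from the next statement.

**Theorem 4.1.** *Let $(F,\Delta)$ be log smooth and abundant, with source $S$. Then $R^\circ(F,\Delta)$ contains $\kappa+1$ elements algebraically independent over $\Omega$, and its transcendence degree over $k$ is at least $\kappa+1+\operatorname{Var}(S)$.*

By Lemma 3.4 and Theorem 3.6 we may assume $\lfloor\Delta\rfloor=0$, so that $S=F$. The case $n=0$ is clear. We make the components of $\Delta$ disjoint by blowing up, and delete those along which no element of $R(F,\Delta)$ has a pole. We choose $s$ with a pole along each remaining component. We argue by induction on $\operatorname{trdeg}_k\Omega$.

Let $\mathcal C$ be the convex cone of all $\mathbf N\in\mathbb D(\mathcal K)$ such that $\Gamma(j(\mathbf N+b\mathbf D))\ne0$ for some $j\ge1$ and some rational $b\ge0$. Put
$$\tau=\sup\{t\in\mathbb Q:\ \mathbf L-t\mathbf A\in\mathcal C\}\in[0,\infty].$$
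Proposition 3.2 gives
$$H^0(L)\subset\langle\Gamma(\mathbf L-t\mathbf A+a\mathbf D)\rangle\qquad\text{for }t<\tau\text{ and }a\gg0. \tag{4.1}$$

### 4.1. The threshold is infinite

This includes the case $\Omega=k$, where $\mathbf A=0$. By (4.1) and (3.1), for every $t$ there is a nonzero $\sigma\in R(F,\Delta)$ of positive degree with $w(\sigma)\ge t\mathbf A(w)$ on all Gauss valuations. For large $t$, the form $\sigma$ is integral, and by Lemma 2.2 so are its products with the $a_i$ and with a suitably scaled basis of $H^0(m(K+\Delta))$. These forms have transcendence degree $\kappa+1$ over $\Omega$ and $\kappa+1+\operatorname{trdeg}_k\Omega$ over $k$, as required.

### 4.2. The threshold is finite

We will show that the pair descends to a smaller field.

**Lemma 4.2.** *There is a linear map $\gamma:\mathbb D(\mathcal K)\to\mathbb R$ such that:*

(i) *$\gamma(\mathbf A)=1$, $\gamma(\mathbf L)=\tau$, and $\gamma([u])=0$ for $u\in\mathcal K^\times$;*

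(ii) *$\gamma(\mathbf N)\le\gamma(\mathbf N')$ if $\mathbf N\le\mathbf N'+a\mathbf D$ on test valuations, for some $a\ge0$;*

(iii) *$\gamma(\mathbf N)\ge0$ if $\sum_{i=1}^r\operatorname{pr}_i^*\mathbf N\ge[u]$ for some $r$ and some $u\in\Omega(F^r)^\times$.*

*Proof.* Give $F^r$ the product boundary and the form $s^{\boxtimes r}$, and let $\mathcal C_r$ be the corresponding cone. Put $\mathbf N_r=\sum\operatorname{pr}_i^*\mathbf N$. A Gauss valuation $W$ of $F^r$ restricts to Gauss valuations $w_i$ of the factors, and $W(s^{\boxtimes r})\ge\sum w_i(s)$. Hence $\mathbf N\in\mathcal C$ implies $\mathbf N_r\in\mathcal C_r$.

Conversely, suppose $\mathbf L_r-rt\mathbf A\in\mathcal C_r$, and let $t'<t$. Proposition 3.2 on $F^r$ gives, for suitable $l$ and $a$, an element $\phi\in\Gamma(l(\mathbf L_r-rt'\mathbf A)+a\mathbf D)$ with nonzero restriction to the diagonal.

For a Gauss valuation $w$ of $F$, the tensor product norm $W=w^{\otimes r}$ is multiplicative [BY]. It is a Gauss valuation. The union of adapted bases of the factors is adapted to $W$, since the dual derivations have norm at most one. So $W(s^{\boxtimes r})=rw(s)$. Also $w(\phi|_{\rm diag})\ge W(\phi)$. It follows that $\mathbf L-t'\mathbf A\in\mathcal C$.

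Thus the threshold of $\mathbf L_r$ is $r\tau$. The rule $\mathbf A\mapsto1$, $\mathbf L_r\mapsto r\tau$ is therefore nonnegative on the part of $\mathcal C_r$ spanned by these two elements. By (2.2), $\mathbf L_r+\mathbf A$ is an order unit for $\mathcal C_r$. The M. Riesz extension theorem extends this rule to a linear form $\gamma^{r}$ which is nonnegative on $\mathcal C_r$.

The forms $\mathbf N\mapsto\gamma^r(\mathbf N_r)/r$ are pointwise bounded in $r$, by (2.2). They satisfy (i) and (ii). By averaging over subsets of the factors, they satisfy (iii) for products of at most $r$ factors. Take a limit along a nonprincipal ultrafilter. ∎

We call $h(\Phi)=\gamma([\Phi])\ge0$ the *height* of $\Phi$. Averaging over conjugates extends it to a Galois invariant height on $\overline{\mathcal K}$. The height of a linear subspace is that of its Plücker coordinates. Polynomial maps over $k$ increase heights at most by a constant factor, and the elements $x$ with $h(1,x)=0$ form an algebraically closed field.

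Let $\Omega_0$ be the field of elements of height zero in $\Omega$. Since $\gamma(\mathbf A)=1$, we have $\Omega_0\ne\Omega$. By (4.1),
$$V\text{ contains tuples }\Phi\text{ of arbitrarily small height with }H^0(L)\subset\langle\Phi\rangle. \tag{4.2}$$

We use the following principle, over any algebraically closed field with such a height.

**(P)** *A constructible subset of projective space containing points of arbitrarily small height contains a point of height zero.*

Indeed, the Zariski closure of its set of points of height $\le\varepsilon$ is independent of $\varepsilon$ for small $\varepsilon$. The linear span of any Veronese image of this closure is spanned by points of arbitrarily small height, so it has height zero. Hence the closure is defined over the field of elements of height zero, and its points over that field are dense.

**Lemma 4.3.** (a) *The space $I$ of $\Omega$-linear relations of a tuple $\Psi\subset\mathcal K$ satisfies $h(I)\le\dim\langle\Psi\rangle\,h(\Psi)$.*

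(b) *Let a subfield $\mathcal M$ be generated over $\Omega$ by a finite dimensional space $\Sigma'\ni1$. Suppose that for each $i$ there is a tuple $\Pi_i\subset\mathcal M$ of height $\le\beta$, whose span contains a nonzero multiple of $\Sigma'^i$ and has dimension $\le c\dim\langle\Sigma'^i\rangle$. If a $\rho$-tuple $\Phi$ has exactly one $\mathcal M$-linear relation $g$, up to scalars, then $h(g)\le\beta+c\rho(\beta+h(\Phi))$.*

*Proof.* (a) Let $r=\dim\langle\Psi\rangle$. The maximal minors of the matrix $(\operatorname{pr}_i^*\psi)_{i\le r,\,\psi\in\Psi}$ are a nonzero multiple of the Plücker coordinates of $I$, up to signs. Apply (iii).

(b) We may assume that $\Pi_i$ is linearly independent. Let $I$ be the space of $\Omega$-relations of $\Pi_i\Phi$. Its dimension $r$ is at least $\dim\langle\Sigma'^{i-d}\rangle$, where $d$ depends only on $g$.

Each $\lambda\in I$ gives an $\mathcal M$-relation $\psi_\lambda g$, and $\lambda\mapsto\psi_\lambda$ is injective. So $u=\det(\operatorname{pr}_\nu^*\psi_{\lambda})$, with $\lambda$ running through a basis of $I$, is nonzero. The Cauchy–Binet formula gives
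$$[u]+\sum\operatorname{pr}_\nu^*[g]\le[I]+\sum\operatorname{pr}_\nu^*[\Pi_i].$$
By (iii), $h(g)\le\beta+h(I)/r$. Use (a) and let $i\to\infty$. ∎

Let $\mathcal L_\varepsilon\subset\mathcal L$ be the field generated over $\Omega$ by the elements $x$ with $h(1,x)\le\varepsilon$. Choose $q_1$ such that $\mathcal L\mathcal K^{q_1}$ is separable over $\mathcal L$. We claim that $\mathcal L^{q_1}\subset\mathcal L_\varepsilon$.

Take $\Phi$ as in (4.2), and a minimal $\mathcal L$-relation $g$ among the $q_1$-th powers of its members. Its length is at most $\dim_{\mathcal L}V+1$. By separability, it stays minimal when raised to the $q$-th power. Lemma 4.3(b) and (3.2) give $qh(g)\le c(1+qh(\Phi))$ for all $q$, with $c$ independent of $\Phi$. So $h(g)\le ch(\Phi)$.

When $h(\Phi)$ is small, the whole relation space is therefore defined over $\mathcal L_\varepsilon$. Since $1\in\Sigma\subset\langle\Phi\rangle$, the claim follows.

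Hence the fields $\mathcal L_\varepsilon$ stabilize as $\varepsilon\to0$. **From now on $\mathcal M$ denotes their stable value.** Both $\mathcal M$ and $\mathcal K$ are generated over $\Omega$ by elements of arbitrarily small height. Our task is to find such generators of bounded degree, first for $\mathcal M$ and then for $\mathcal K$.

**Lemma 4.4.** *There is $q_2$ such that, for every $\varepsilon>0$, there are an $\mathcal M$-linear injection $\iota:\omega_{\mathcal M/\Omega}\to\omega_{\mathcal K/\Omega}^{\otimes q_2}$ and $\mathbf E\in\mathbb D(\mathcal K)$ with $\gamma(\mathbf E)\le\varepsilon$ and $[\iota\sigma]\le[\sigma]+\mathbf E$ on test valuations. Here forms on a subfield are measured by the restricted valuations.*

*Proof.* Put $\mathcal M_i=\mathcal M\mathcal K^{p^i}$. For a fixed large $i$, the field $\mathcal M_i$ has a separating transcendence basis $y$ over $\mathcal M$ of arbitrarily small height. Since $dy_\nu=-y_\nu^2\,d(1/y_\nu)$, the map $\sigma\mapsto\sigma\wedge dy$ has error at most $2n[1,y]$. It remains to pass from $\omega_{\mathcal M_{i+1}}$ to $\omega_{\mathcal M_i}^{\otimes p}$ a bounded number of times.

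Choose $x\subset\mathcal M$, of small height, forming a $p$-basis of $\mathcal M_{i+1}/\mathcal M_i^p$. Choose a $p$-basis $y$ of $\mathcal M_i/\mathcal M_{i+1}$. Then $(x,y^p)$ is a $p$-basis of $\mathcal M_{i+1}$, and we set
$$\iota(dx\wedge d(y^p))=(dx\wedge dy)^{\otimes p}.$$
For any other pair $(x',y')$ of such relative $p$-bases, the chain rule gives
$$\iota(dx'\wedge d(y'^p))=(dx/dx')^{p-1}(dx'\wedge dy')^{\otimes p},$$
where the Jacobian $dx/dx'$ is taken over $\mathcal M_i^p$.

A test valuation has no defect in $\mathcal M_i/\mathcal M_i^p$. So each step of degree $p$ in this extension is monogenic on valuation rings. We can therefore choose $(x',y')$ adapted on $\mathcal M_i$, with $(x',y'^p)$ adapted on $\mathcal M_{i+1}$. The error is then at most $2n(p-1)[1,x]$. ∎

Fix a finite dimensional space $\Sigma'\subset\Omega[\Sigma]\cap\mathcal M$ which contains $1$ and generates $\mathcal M$.

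**Lemma 4.5.** *There are an integer $a_*\geq1$ and $c\geq0$ with the following property. For each $\varepsilon>0$ there are $\mathbf E$ with $\gamma(\mathbf E)\le\varepsilon$, and tuples $\Upsilon_a\subset\mathcal M$ indexed by the positive multiples $a$ of $a_*$, such that*
$$\Sigma'\subset\langle\Upsilon_a\rangle,\qquad\Upsilon_a\subset\Gamma(\mathbf E+(a+c)\mathbf D).$$
*Moreover, $\Upsilon_{a_*}$ lies in a finite dimensional $\Omega$-space independent of $\varepsilon$.*

*Proof.* Take a $p$-basis $z\subset\Sigma'$ of $\mathcal M$, and take $\psi,\Pi_i$ from (3.2). After scaling $z$, there are constants $c_1,c_2$ such that $[\theta\,dz]\le aq\mathbf D+c_2\mathbf A$ on test valuations for all $\theta\in\Pi_{aq-c_1}$.

Let $a_*$ be large and divisible by the ramification indices over $\mathcal M$ of the components of $D$. Using the Cartier operator of $\mathcal M$, put $\sigma=C^e(\theta\,dz)$. Then
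$$[\sigma]\le a\mathbf D+c_2\mathbf A/q .$$
These forms span a space containing $\Sigma'\psi\,dz$, because
$$x\psi\,dz=C^e\big(x^q\psi^q\textstyle\prod z_i^{q-1}\,dz\big).$$

Let $\Upsilon_a$ consist of the functions $\sigma/\psi\,dz=\iota\sigma/\iota(\psi\,dz)$. The form $\iota(\psi\,dz)^m$ is a function times $s^{q_2}$, and $w(s)\le\mathbf D(w)$. So the required bound holds with $c=q_2/m$, once $q$ is large. Finally, for a fixed $\iota$ and $a=a_*$, the forms $\iota\sigma$ have bounded poles on $F$. This gives the last assertion. ∎

We apply Lemma 4.3(b) to the field $\mathcal M^q$, taking for $\Pi_i$ the monomials of degree $i$ in the $q$-th powers of $\Upsilon_{a_*}$. Now $\beta$ can be made arbitrarily small. We obtain:

**(R)** *For fixed $q\ge1$ and fixed length, the space of $\mathcal M^q$-linear relations of a tuple $\Phi\subset\mathcal K$ has height $O(h(\Phi))$.*

For $t<\tau$, consider the $\mathcal M$-span of all the sets $\Gamma(\mathbf L-t\mathbf A+a\mathbf D)$ with $a\in a_*\mathbb N$. Consider also the subspace spanned by those of their elements that lie in $H^0(L+aD-\lceil\Delta\rceil)$. As $t$ increases to $\tau$, these spaces decrease. They stabilize to $V'$ and $V''\subset V'$ respectively.

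By Proposition 3.2, $H^0(L)\subset V'$ and $H^0(L+D-\lceil\Delta\rceil)\subset V''$. Multiplying basis vectors by members of suitable $\Upsilon_a$ equalizes their coefficients of $\mathbf D$. So $V'$ has $\mathcal M$-bases $\mathbf e_j$, each beginning with a basis of $V''$, such that $h(\mathbf e_j)\to0$.

Let $G\subset\mathbb P(V')$ be the projective $\mathcal M$-variety with function field $\mathcal K$ defined by $V'$. It is geometrically irreducible, though perhaps not geometrically reduced. Let $\mathcal G\subset GL(V')$ be the stabilizer scheme of $G$ and $V''$. Let $\mathcal G^{\rm sm}$ be its largest smooth subgroup, which contains all points of $\mathcal G$ over separable extensions of $\mathcal M$ [CGP, Lemma C.4.1].

**Lemma 4.6.** *The identity component of $\mathcal G^{\rm sm}$ is solvable.*

*Proof.* Otherwise, after a finite separable extension of $\mathcal M$, the group $\mathbb G_m$ acts nontrivially on $G$ and preserves $V''$. The function field is then $\mathcal K_1(x)$, where $\mathcal K_1$ is the field of invariants and $x$ is an eigenfunction. The non-invariant prime divisors on the normalization of $G$ correspond to the monic irreducible polynomials $g\ne x$ in $\mathcal K_1[x]$.

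The generic fiber $U$ of $F\setminus D$ over $\mathcal M$ is open in $G$, since $H^0(L)\subset V'\subset H^0(U,L)$. All regular functions on $U$ are algebraic over $\mathcal M$. Every non-invariant divisor meets $U$: otherwise $g(\lambda x)/g(x)$, for general $\lambda\in\Omega$, would be regular on $U$ and transcendental. No such divisor lies in $\Delta$, since the base locus of $V''$ is invariant and meets $U$ in $\operatorname{Supp}\Delta$.

So $s$ has order zero along all non-invariant divisors. Hence $s=x^a(d\log x)^m\otimes s_1$, with $s_1$ a pluricanonical form on $\mathcal K_1$. Its order at $x=0$ or at $x=\infty$ is at most $-m$. But $s$ is locally a product of logarithmic forms, one of which is regular. So its order along any divisorial valuation of a finite separable extension is greater than $-m$, a contradiction. ∎

Call a sequence in $\mathcal K$ *bounded* if the polar divisors of its terms have bounded degree.

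**Lemma 4.7.** *After passing to a subsequence, there are $l\ge1$ and a bounded sequence of nonzero functions*
$$u_j=\sum_{|I|=l}g_{j,I}\,\mathbf e_j^I,\qquad\text{with }g_j\subset\mathcal M\text{ and }h(g_j)\to0 .$$

*Proof.* *The thickened fiber.* Put $\Lambda=\overline{\mathcal M}$. For a $p$-basis $z$ of $\mathcal M$ we have
$$\mathcal P_q=\Lambda\otimes_{\mathcal M^q}\mathcal M=\Lambda[T]/(T_i^q),$$
which is an $\mathcal M$-algebra through $z\mapsto z+T$. The groups $\mathcal G(\mathcal P_q)$ are the groups of $\Lambda$-points of an inverse system of algebraic groups. Images of algebraic groups are closed, so this system is Mittag-Leffler.

The stable image in $\mathcal G(\Lambda)$ therefore lifts to $\Lambda[[T]]$, whose fraction field is separable over $\mathcal M$. So we can fix $q$ such that $\mathcal G(\mathcal P_q)$ maps into $\mathcal G^{\rm sm}(\Lambda)$. This persists after an algebraically closed extension of $\Lambda$.

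*Passage to a limit.* By Lemma 4.5, $\mathcal M$ has $p$-bases $z_j$ with $h(1,z_j)\to0$, made of ratios of elements of a fixed finite dimensional $\Omega$-subspace of $\mathcal M$.

Form an ultrapower $\Lambda^*$ along a nonprincipal ultrafilter, with the limit height, which has values in $[0,\infty]$. The bounded sequences in $\mathcal M$ form a subfield $\mathcal M^b$. It is algebraically closed in $\mathcal M^*$, because the poles of a root of a monic polynomial are bounded by those of its coefficients. Let $\Lambda'\subset\Lambda^*$ be the algebraic closure of $\mathcal M^b$.

Put $z=(z_j)$. The algebra $\mathcal P=\Lambda'\otimes_{\mathcal M^q}\mathcal M$ has the basis $1\otimes z^a$, $0\le a_i<q$. In this basis its multiplication and its residue map have coefficients of height zero.

*A frame of height zero.* Fix a degree in which the equations of $G$ define it as a scheme. A *frame* is a basis $\mathbf e$ of the $\mathcal P$-module $\mathcal P\otimes_{\mathcal M}V'$ beginning with a basis of $\mathcal P\otimes V''$. Write the $\mathcal P$-span of the equations of $G$ in the basis $z^a\mathbf e^I$. This gives a point $\xi(\mathbf e)$ of a Grassmannian over $\Lambda'$.

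These points form one orbit of the group of changes of frame. For each fixed $i$, (R) shows that $\xi(\mathbf e_i)$ has height $O(h(\mathbf e_i))$. By (P), there is a frame $\mathbf e'$ with $h(\xi(\mathbf e'))=0$.

Let $\mathcal H$ be the stabilizer of $\xi(\mathbf e')$, reduced modulo the maximal ideal of $\mathcal P$. By the choice of $q$ and Lemma 4.6, its identity component is solvable. In the reduced coordinates $\bar{\mathbf e}'$, both $\mathcal H$ and $(G_{\Lambda'})_{\rm red}$ are defined over the field of elements of height zero.

The Lie–Kolchin theorem, followed by a product over cosets, gives a homogeneous polynomial $\chi$ of positive degree over that field. Its class in the coordinate ring of $(G_{\Lambda'})_{\rm red}$ is nonzero and $\mathcal H$-semi-invariant. Put $u=\chi(\bar{\mathbf e}')$, a nonzero element of the ultrapower of $\overline{\mathcal K}$.

The sequence $\mathbf e=(\mathbf e_j)$ is a frame over $\Lambda^*$, and $h(\xi(\mathbf e))=0$ by (R). Elements of height zero form an algebraically closed field. So some change of frame $\alpha$, with entries of height zero, satisfies $\xi(\alpha\mathbf e)=\xi(\mathbf e')$. By semi-invariance, $u$ is a $\Lambda^*$-multiple of $\chi(\bar\alpha\mathbf e)$.

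Thus $u=(u_j)$ has two descriptions. It is a homogeneous polynomial over $\Lambda'$ in a fixed basis of $V'$. It is also a homogeneous polynomial in $\mathbf e$ whose coefficient tuple has height zero.

*Descent to $\mathcal M$.* The number of conjugates of $u_j$ over $\mathcal K$ is bounded. Both descriptions are preserved when we take the product of these conjugates and raise it to a fixed large power $q'$ of $p$.

The result lies in $\Lambda W$, where $W$ is the $\mathcal M$-span of the $q'$-th powers of the monomials of a fixed degree in $V'$. For large $q'$, an $\mathcal M$-basis of $W$ is independent over $\Lambda$, since $\mathcal M\mathcal K^{q'}/\mathcal M$ is regular. So the coordinates of $u_j$ are Galois invariant, and they lie in $\mathcal M$ after increasing $q'$.

In a fixed basis of $W$ these coordinates belong to $\Lambda'\cap\mathcal M^*=\mathcal M^b$. So $(u_j)$ is bounded. In a basis of $W$ made of monomials in $\mathbf e_j$, they have height tending to zero, by the second description and (R). ∎

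*Generators of bounded degree.* Put $\mathbf N_j=l[\mathbf e_j]+[g_j]$. Then $\mathbf N_j\ge[u_j]$ and $\gamma(\mathbf N_j)\to0$. Since $H^0(L)\subset V'$, we have $\mathbf N_j\ge lL$ at the prime divisors that are trivial on $\mathcal M$.

The other components of $(\operatorname{div}u_j+lL)^+$ outside $D$ have bounded total degree, and they do not dominate the image of the map given by $\Sigma$. So some nonzero $\psi_j\in\langle\Sigma^b\rangle$, with $b$ bounded, vanishes on them with at least their multiplicities. Divide $u_j$ and $g_j$ by $\psi_j$. Now $\mathbf N_j\ge lL$ at all prime divisors outside $D$.

Replace $\mathbf N_j$ by $\min(\mathbf N_j,[u_j,\Phi_0^l])$ and apply Proposition 3.2, with $a_0$ independent of $j$. We then absorb a term $\varepsilon_j\mathbf A$, $\varepsilon_j\to0$, into $\mathbf N_j$. For any fixed integer $b\geq1$, we obtain tuples
$$\Psi_j\subset\Gamma(\mathbf N_j+a_0\mathbf D),\qquad\Psi_j'\subset\Gamma(\mathbf N_j+(a_0+b)\mathbf D)$$
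which satisfy
$$H^0(lL)\subset\langle\Psi\rangle\subset H^0(E),\qquad H^0(lL)\subset\langle\Psi'\rangle\subset H^0(E+bD). \tag{4.3}$$
Here $E$ is an effective divisor in a fixed linear system, independent of $j$ and $b$. We may take the lengths of the tuples to be independent of $j$.

*Descent of the pair.* Let $J\Psi$ be the tuple of Jacobians of $n+1$ members of $\Psi$, and put $\nu=m(n+1)$. On test valuations $[(J\Psi)^m/s]\le\nu[\Psi]+\mathbf D$. Hence the tuple
$$\Xi=\big(\Psi^{\nu b}\Psi',\ \ \Psi\,(J\Psi)^{mb}/s^b\big)$$
has height at most $(\nu b+1)\gamma(\mathbf N_j)$ when $(\Psi,\Psi')=(\Psi_j,\Psi_j')$.

The data $(E,\Psi,\Psi')$ satisfying (4.3) form a constructible family. The images of $F$ under the associated birational maps $\Xi$ are cut out set-theoretically by equations of one fixed degree. Apply Lemma 4.3(a) and (P) to these spaces of equations. We find data (4.3) for which the image is defined over $\Omega_0$.

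Thus $\mathcal K$ is the base change of a function field $\mathcal K_0/\Omega_0$ which contains all ratios of entries of $\Xi$. In particular the forms $\psi's^b/\psi$, for nonzero $\psi\in\Psi$ and $\psi'\in\Psi'$, are defined over $\Omega_0$. So the function
$$o(w)=\min w(\Psi's^b)-\min w(\Psi)$$
on normalized divisorial valuations of $\mathcal K/\Omega$ is invariant under $\operatorname{Aut}(\Omega/\Omega_0)$.

Let $a(w)$ be the discrepancy with respect to $(F,\Delta)$. Since $\operatorname{Supp}\Delta$ is smooth, $a(w)\ge0$ unless $w$ is a component of $\Delta$. There is an integer $c$, depending only on $\deg E$ and $\Delta$, with $w(E)\le c(1+a(w))$. This is the usual bound of log canonical thresholds by multiplicities.

We take $b=2c+1$. For a component of $\Delta$, (4.3) gives $o(w)\le-b+c<-c$. For any other $w$ it gives $o(w)\ge bm\,a(w)-w(E)\ge-c$. Thus $\operatorname{Aut}(\Omega/\Omega_0)$ permutes the finitely many components of $\Delta$. Their centers on every model of $\mathcal K_0$ are therefore defined over $\Omega_0$, and they are prime divisors on some such model.

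Spread out $(F,\Delta)$, with its birational map to this model, over a variety defined over $\Omega_0$. Let $(F_0,\Delta_0)$ be a general closed fiber. It is log smooth with smooth boundary, has function field $\mathcal K_0$, and has the same boundary valuations and coefficients as $(F,\Delta)$.

Both log canonical rings consist of the forms with the prescribed pole bounds along these valuations and no pole along any other divisorial valuation. So
$$R(F,\Delta)=R(F_0,\Delta_0)\otimes\Omega .$$
The same comparison with a fixed twist shows that $(F_0,\Delta_0)$ is abundant. As $\operatorname{trdeg}_k\Omega_0<\operatorname{trdeg}_k\Omega$, Theorem 4.1 follows by induction. ∎

### 4.3. Proof of Theorems 1.1 and 1.2

Take $\Omega=\overline{k(Y)}$, so that $\mathcal K=k(X)\Omega$. Let $Z\subset X$ be a prime divisor, with $\operatorname{ord}_Z|_{k(Y)}=e_Zv_Z$, where $e_Z=0$ if $Z$ is horizontal. Let $w$ extend $\operatorname{ord}_Z$ to $\mathcal K$. It is a Gauss valuation if $e_Z>0$, and a multiple of a divisorial valuation otherwise.

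**Lemma 4.8.** *If $\sigma$ is a rational relative $j$-canonical form on $X/Y$ and $\theta$ is a rational $j$-canonical form on $Y$, then*
$$\operatorname{ord}_Z(\sigma\otimes\theta)\ge w(\sigma)+e_Zv_Z(\theta)+j\max(e_Z-1,0).$$

*Proof.* Let $\mathcal O_v\subset\mathcal O_Z$ be the two valuation rings. Let $\mathcal O'$ be the normalization of $\mathcal O_v$ in a finite extension of $k(Y)$ over which a basis $x$ adapted to $w$ is defined. Then $B=\mathcal O_Z\otimes_{\mathcal O_v}\mathcal O'$ is a Gorenstein domain.

By flat base change and duality, its normalization has relative dualizing module $\mathfrak c\cdot\omega_{\mathcal O_Z/\mathcal O_v}$, where $\mathfrak c$ is the conductor. At the center of $w$ this module contains $dx$; see [KW] for these compatibilities of regular differential forms. This proves the lemma when $e_Z\le1$.

In general, enlarge $\mathcal O'$ so that it contains an $e_Z$-th root $t'$ of a uniformizer of $\mathcal O_v$. Let $\varpi$ be a uniformizer of $\mathcal O_Z$. The conductor of $\mathcal O_Z[t']$ in $\mathcal O_Z[t'/\varpi]$ is generated over the latter ring by $\varpi^{e_Z-1}$. By flatness, $\mathfrak c\subset\varpi^{e_Z-1}\mathcal O_w$, which gives the remaining term. ∎

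Let $\mathcal R$ be the ring of integral $j$-canonical forms $\sigma$ on $\mathcal K/\Omega$, $j\geq0$, with $w(\sigma)\ge-jd_Z$ for every horizontal $Z$ and every extension $w$ of $\operatorname{ord}_Z$. It contains $R^\circ(F,\Delta_F)$ and is stable under $\operatorname{Aut}(\Omega/k(Y))$. Taking symmetric functions of conjugates, and then $p$-th powers, shows that $\mathcal R$ is integral over its subring $\mathcal R_0$ of forms defined over $k(Y)$.

By Theorem 4.1, the ratios of elements of $\mathcal R_0$ of equal degree have transcendence degree at least $\kappa$ over $k(Y)$, and at least $\kappa+\operatorname{Var}(S)$ over $k$.

Let $\sigma\in\mathcal R_0$, and let $\theta$ satisfy (1.1), both of degree $j$. Lemma 4.8 gives $\operatorname{ord}_Z(\sigma\otimes\theta)\ge-jd_Z$ for all $Z$. So $\sigma\otimes\theta$ is a section of $j(K_X+\Delta)$. The ratios of these sections include those of $\mathcal R_0$ and those of the forms $\theta$, and the latter lie in $k(Y)$. Theorem 1.1 follows.

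For Theorem 1.2, let $Z$ range over all divisorial valuations of $k(U)$. Put $d_Z=0$ for the prime divisors of $U$ and $d_Z=1$ for the others. The logarithmic pluricanonical forms of $V$ satisfy (1.1), and the same proof applies. ∎

## 5. Further results and remarks

*Proof of Corollary 1.3.* A good minimal model gives the required growth estimate. For log canonical threefolds with $p>42$, such a model exists by [Wa] and [BWX].

Suppose $\kappa\ge n-2$. It is enough to prove $\dim_{\mathcal L}V<\infty$. Indeed, Lemma 2.3, with denominators cleared as in Corollary 3.3, then embeds $H^0(L+aD)$ in a fixed number of copies of $H^0((a+c)D)$.

The generic fiber $U$ of $F\setminus D$ over $\mathcal L$ is regular of dimension at most two, and $H^0(U,\mathcal O_U)=\mathcal L$. If $\dim U\le1$, then $U$ is proper and we are done.

Otherwise, choose a regular compactification $G$ of $U$ which maps to $F$. Let $\Delta_G$ be the strict transform of $\Delta_F$ plus the reduced exceptional divisor, which we may assume to be snc. Then $K_G+\Delta_G$ has Iitaka dimension zero. It is $\mathbb Q$-linearly equivalent to an effective divisor with support $G\setminus U$. By the minimal model program and abundance for surfaces over arbitrary fields [Ta], this divisor is contracted to points. Hence $H^0(U,L)\supset V$ is finite dimensional. ∎

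**Remark 5.1.** The variation of the source in Theorem 1.1 cannot be replaced by the number of moduli of the pairs $(F,\Delta_F)$. Let $E$ be an elliptic curve and $\mathcal P$ the Poincaré bundle on $E\times\hat E$. Take $X=\mathbb P(\mathcal O\oplus\mathcal P)\to\hat E$, with the two sections of the $\mathbb P^1$-bundle as boundary. The fibers vary, but $K_X+\Delta\sim0$.

**Remark 5.2.** For log canonical pairs the geometric generic fiber cannot be replaced by the generic fiber, even over a base of maximal Albanese dimension.

Let $p=2$. Let $Y\to A$ be the double cover of an abelian surface obtained by taking the square root of a general section of a sufficiently ample square. The surface $Y$ has $A_1$ singularities and is of general type. The Frobenius of $A$ factors as $A'\to Y\to A$, with both maps of degree two.

Over the smooth locus of $Y$, the abelian surface $A'$ embeds as a bisection $\Delta^\circ$ of a $\mathbb P^1$-bundle $X^\circ$. The divisor $K_{X^\circ}+\Delta^\circ$ is pulled back from the base and is trivial on $\Delta^\circ$. So any log smooth compactification $(X,\Delta)$ satisfies $\kappa(K_X+\Delta)\le0$. Yet the generic fiber is a log canonical pair of Kodaira dimension zero, and $\kappa(Y)=2$.
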